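# The Crossing Number is Linear in the Pair-Crossing Number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a graph that can be drawn with $k$ crossing pairs of edges can also be drawn with $O(k)$ crossings. This is optimal up to the constant factor, and improves on the best published bound, $O(k^{3/2})$. The proof's bookkeeping resembles the one-sided charging that defines gap-planar graphs: crossings are charged to edges of bounded load, and the bound is lowered until no charge is left.

## 1 Introduction

The *crossing number* $\mathrm{cr}(G)$ of a graph $G$ is the minimum number of crossing points in a drawing of $G$. The *pair-crossing number* $\mathrm{pcr}(G)$ is the minimum number of pairs of edges that cross. Clearly $\mathrm{pcr}(G)\le \mathrm{cr}(G)$. Pach and Tóth [13], and independently Mohar, noticed that the usual uncrossing argument does not give the converse, since exchanging two subarcs can create many new crossing pairs. Moreover, if the set of crossing pairs is prescribed, then exponentially many crossings may be needed [10]. It has since been open how fast $\mathrm{cr}(G)$ can grow with $k=\mathrm{pcr}(G)$; see, e.g., the survey [14].

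The first upper bound was $2k^2$ [13]. Valtr [18] and Tóth [16] saved logarithmic factors. Separators in string graphs then led to the bounds $O(k^{7/4}\log^{3/2}k)$ of Tóth [17], $O(k^{3/2}\log^2k)$ of Matoušek [12], $O(k^{3/2}\log k)$ of Karl and Tóth [8], and $O(k^{3/2})$ of Solé Pi [15]. Improving on Kolman and Matoušek [9], Solé Pi also proved the bound $O((k+\sum_v\deg(v)^2)\log n)$ for $n$-vertex graphs. In the local version of the problem each edge crosses at most $k$ others, and Fox, Pach, and Suk [6] obtain a drawing with $O(k^3)$ crossings per edge.

Our bookkeeping resembles an idea of Bae et al. [1]. They call a drawing *$k$-gap-planar* if every crossing can be charged to one of its two edges so that no edge is charged more than $k$ times. An edge may thus be crossed arbitrarily often, provided that the other edges pay. We charge whole groups of crossings in a similar way. The edges that pay are called *light*, and each carries fewer than $D$ charges. Groups between two *heavy* edges remain uncharged. We show that a drawing minimizing a suitable potential has so few uncharged groups that $D$ can be halved at no cost. The results are as follows:

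- Every graph satisfies $\mathrm{cr}(G)=O(\mathrm{pcr}(G))$ (Section 3). The constant is absolute, and we make no attempt to optimize it.
- The same holds on every fixed surface, with a constant that depends on the surface (Section 3).

Redrawing an arc alongside another edge is a standard operation in this area (see, e.g., [8, 17]), and like [8, 15] we use Lee's separator theorem. The new ingredients are the potential and the inequalities obtained by averaging over many redrawings.

Section 2 defines the potential. Section 3 derives the main theorem from two lemmas. Section 4 describes the redrawing operations, and Sections 5 and 6 prove the two lemmas. Section 7 lists open problems.

## 2 Preliminaries and basic results

In a *drawing*, edges are simple arcs with no vertex in their interiors. Two edges share finitely many interior points, each a proper crossing, and no three edges share one. The *crossing graph* has the edges as vertices, two being adjacent if they cross. It is a *string graph*, that is, an intersection graph of arcs in the plane.

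We use one external result. A gap has been reported in its original proof (see [3]); we refer to [2] for a recent treatment.

**Theorem 1** (Lee [11]). *The vertices of a string graph with $n$ vertices and $m$ edges can be partitioned into $V_0,V_1,V_2$ so that $|V_0|=O(\sqrt m)$, $|V_1|,|V_2|\le 2n/3$, and no edge joins $V_1$ to $V_2$. For every fixed $h$, the same holds for intersection graphs of connected subgraphs of a $K_h$-minor-free graph.*

Repeated separation, in the manner of [7] and [5], gives the following.

**Lemma 2.** *Let $F$ be a set of edges in a string graph on $n_0$ vertices, all of whose subgraphs have average degree at most $z$, where $z\ge1$. Then some nonempty set of $n=O(z)$ vertices spans at least $n|F|/(2n_0)$ edges of $F$.*

*Proof.* For some constant $c\geq 1$, every $n$-vertex subgraph has a partition as in Theorem 1 with $|V_0|\le c\sqrt{zn}$. Start with the whole vertex set. While some part has $n>600c^2z$ vertices, replace it by $V_0\cup V_1$ and $V_0\cup V_2$. Both have between $n/3$ and $3n/4$ vertices.

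By induction, a part with $n\ge200c^2z$ vertices yields final parts of total size at most $2n-14c\sqrt{zn}$; the inductive step uses $28/\sqrt3>16$. Thus the final parts cover all edges and have total size at most $2n_0$. The claim follows by averaging. ∎

**Configurations.** Let $A$ be a large absolute constant, and let $\varepsilon=A^{-2}$. For a *scale* $D>0$, put $S=AD$. We write $X\lesssim Y$ for $X=O(Y)$. **Implied constants never depend on $A$, $D$, or $G$.**

A *configuration* at scale $D$ is a drawing of a subdivision of $G$, whose edges we call *strings*, with the following data.

- Every string is *light*, *heavy*, or *dead*.
- Every crossing pair of strings is *active* or *passive*. Pairs containing a light string are active, and pairs containing a dead string are passive. In particular, light strings do not cross dead ones.
- The crossings of each active pair are partitioned into nonempty sets called *contacts*. Only a pair of one light and one heavy string may have more than one contact.
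- Writing $d_x$ for the number of contacts of a string $x$, we have $d_g<D$ for every light $g$.

The two strings of an active pair are *partners*, and $c=(x,y)$ means that $c$ is a contact of $x$ and $y$. The *interval* of $c$ on $x$ is the smallest subarc of $x$ containing $c$. The *hull* $\sigma_x(y)$ is the smallest subarc of $x$ containing all its crossings with the partner $y$.

The *weight* of a heavy string $f$ is $\omega_f=1$, and that of a light string $g$ is $\omega_g=\min\{1,\sqrt{d_g/D}\}$. When viewed on a heavy string $f$, a contact $c=(f,y)$ has weight $\omega_c=\omega_y$, and is light or heavy according to $y$. Two contacts on $f$ *overlap* if their intervals intersect. We define:

- $s_f$, the *size* of $f$, as the total weight of its contacts;
- $P_f$ as the number of overlapping pairs of light contacts on $f$;
- $\delta_f$ as the maximum number of light contacts on $f$ whose intervals share a point.

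Let $w_x=1$ for heavy $x$ and $w_x=\varepsilon$ for dead $x$. Let $H$ be the number of active pairs of heavy strings. The *potential* is $\Phi=\Phi_0+\Phi_1+\Phi_2$, where
$$
\Phi_0=\sum_{\substack{\text{crossings of}\\ \text{passive pairs }x,y}}w_xw_y,\qquad
\Phi_1=AH+A\sum_{g\text{ light}}d_g(4-\omega_g),\qquad
\Phi_2=\sum_{f\text{ heavy}}\Big(S+\frac{s_f^2+P_f}{S}\Big).
$$
At a given scale, $\Phi$ takes finitely many values below any bound. Hence it has a minimum $\Phi^*(D)$, and we call a configuration attaining it *optimal*.

As a function of $d_g$, the term $d_g(4-\omega_g)$ has slope between $5/2$ and $4$. In particular, we have the following.

**Property 3.** *Erasing crossings, for instance by removing a loop of a self-crossing curve, does not increase $\Phi$.*

The next property restores the bound on light strings whenever one of our operations violates it.

**Property 4.** *If a light string $g$ has $D\le d_g\le4D$, then declaring it heavy, and merging contacts as required, decreases $\Phi$ by at least $Ad_g/2$.*

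*Proof.* The term $3Ad_g$ disappears. The new terms total at most $Ad_g+S+2d_g^2/S\le 2Ad_g+8d_g/A$. No other term increases. ∎

## 3 Crossing number of graphs with few crossing pairs

In this section we prove our main result.

**Theorem 5.** *There is an absolute constant $C$ such that $\mathrm{cr}(G)\le C\cdot\mathrm{pcr}(G)$ for every graph $G$.*

Let $N$ be the number of heavy strings in a configuration, and put
$$R=\sum_{g\text{ light}}d_g\omega_g,\qquad M=R+\sum_{f\text{ heavy}}s_f\le 2R+2H.$$
We need two facts about optimal configurations. Their proofs are deferred to Sections 5 and 6.

**Lemma 6.** *If $A$ is large enough, then every optimal configuration satisfies $\sum_f(s_f^2+P_f)\lesssim SM$ and $\sum_f s_f^3\lesssim S^2M$.*

**Lemma 7.** *Let $\eta>0$, and let $A$ be large enough in terms of $\eta$. Then every optimal configuration at a scale $D\ge1$ satisfies $H\le\max\{R,\eta SN\}$.*

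*Proof of Theorem 5.* Take a drawing with $k$ crossing pairs and a power of two $D>k$. Declare every edge light. This shows that $\Phi^*(D)\le8Ak$.

We claim that $\Phi^*(D/2)\le\Phi^*(D)$ whenever $D\ge1$. Take an optimal configuration, halve the scale, and apply Property 4 to the light strings with $d_g\ge D/2$. The weight of every other light string grows by a factor of $\sqrt2$. So every light string $g$ releases at least $0.4Ad_g\omega_g$. Every heavy string $f$ releases $S/2$, while its term $(s_f^2+P_f)/S$ at most quadruples. By Lemmas 6 and 7, the potential changes by at most
$$-0.4AR-SN/2+O(R+\eta SN).$$
This is nonpositive if we first choose $\eta$ small and then $A$ large. Therefore $\Phi^*(1/2)\le8Ak$.

For $D<1$, light strings have no contacts, so $\Phi^*(D/2)\le2\Phi^*(D)$. Furthermore, $R=0$ and all sizes are integers. Lemma 6 then gives $M\le\sum_fs_f^3\lesssim S^2M$. This forces $M=0$ once $S$ is below an absolute constant.

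We thus reach a configuration with $\Phi\lesssim A^2k$ and no active pair. Each of its crossings contributes at least $\varepsilon^2$ to $\Phi_0$. Suppressing the subdivision vertices and removing loops gives a drawing of $G$ with $O(A^6k)$ crossings. ∎

All our redrawings take place in thin neighborhoods of arcs, and the plane enters only through Theorem 1. Graphs embeddable in a fixed surface exclude a fixed complete minor. The second part of Theorem 1 therefore yields the following.

**Corollary 8.** *For every surface $\Sigma$ there is a constant $C_\Sigma$ such that every graph drawn on $\Sigma$ with $k$ crossing pairs of edges can be drawn on $\Sigma$ with at most $C_\Sigma k$ crossings.*

## 4 Redrawing strings

### 4.1 Drawing along roads

Choose at most three strings, called *roads*, and a union $Z$ of at most six subarcs of roads, where single points are allowed. A crossing of two roads is a *junction* if it belongs to $Z$ on both roads, and an *overpass* otherwise. A *route* is a concatenation of at most three subarcs of roads, called *legs*, in which consecutive legs meet at junctions.

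We erase the roads. From other strings we erase some subarcs that begin and end at crossings with roads, extending each very slightly. For every erased arc we are given a route between its ends; the route for a road is the road itself. A crossing of a road with a non-road string is *fixed* if that string has not been erased there.

**Lemma 9.** *The routes can be drawn so that the following hold.*

1. *A leg $\alpha$ stays close to $\alpha$, or to $\alpha\cup Z$ if $\alpha$ meets $Z$. It passes each fixed crossing and each overpass there $O(1)$ times, and meets old curves only at fixed crossings.*
2. *Away from overpasses, two legs cross $O(1)$ times, and only if they are intersecting subarcs of one road or both meet $Z$.*

*If there is one road and $Z=\emptyset$, then $O(1)$ can be replaced by "at most once".*

*Proof.* Glue the roads at the junctions only. Split the resulting graph into the components of $Z$ and the remaining $O(1)$ arcs. Turn each component of $Z$ into a tree by deleting tiny arcs that contain no crossing. Each part now has a thin neighborhood that is a disk, and these disks overlap themselves or one another only at overpasses.

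Every leg consists of $O(1)$ passages through disks. Give the passages distinct endpoints on the boundaries, consistently between adjacent disks. Identify each disk with a round disk in which a transversal of each tree edge, each fixed crossing, and each overpass is a straight chord. Draw the passages as straight chords too, in general position. Two passages cross at most once, and only if their paths in the tree meet. A passage crosses a transversal only if the transversal meets its path. ∎

### 4.2 The effect on the potential

Replacing a subarc of $x$ by a new curve is a *cut* if we subdivide $x$ at both ends of the subarc. The remaining *pieces* keep the label of $x$, and the new curve is a dead string. The replacement is a *bypass* if $x$ is heavy and the new curve remains part of it. An uncut string is its own only piece.

In a *surgery*, the roads become dead, each light string is cut at most three times, and each heavy string is cut at most once. Bypasses are unrestricted, but no new curve may cross a light string.

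A contact $c$ has one *descendant* for each pair of pieces that still share a crossing of $c$. A new crossing of two heavy strings joins their contact if they have one, and is passive otherwise. If two uncut heavy partners lose all their old crossings but get new ones, we may also choose to keep them active. Their contact then counts as a descendant of the old one. Finally, we apply Properties 3 and 4.

Ignoring light strings without contacts, define *prices*
$$\pi_f=1+\frac{s_f}{S}\quad(f\text{ heavy}),\qquad \pi_g=1+\frac1{d_g}\sum_{c=(g,f),\ f\text{ heavy}}\frac{s_f}{S}\quad(g\text{ light}).$$
For a contact $c=(g,y)$ with $g$ light, let $o(c)$ be the number of other light contacts that overlap $c$ on $y$, or $0$ if $y$ is light. A contact *encloses* a subarc $\sigma$ of $f$ if it has crossings on both sides of $\sigma$. Put
$$
\chi(g)=Ad_g+\sum_{c=(g,y)}\Big(\omega_y\pi_y+\frac{o(c)}S\Big),\qquad
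\chi_f(\sigma)=S+\frac{\delta_f^2}{S}+\sum_{c=(f,y)\text{ enclosing }\sigma}(A+\omega_y\pi_y).
$$
For a piece $f'$ of a heavy string $f$, let $s^\circ(f')$ be the total old weight of the contacts of $f$ that have a descendant on $f'$.

**Lemma 10.** *If $Y$ contacts have no descendant in a surgery, then $\Phi_1+\Phi_2$ changes by at most*
$$-AY-\frac1S\sum_{f\text{ heavy}}\Big(s_f^2-\sum_{f'}s^\circ(f')^2\Big)+O\Big(\sum_{g\text{ light, cut}}\chi(g)+\sum_{f\text{ heavy, cut at }\sigma}\chi_f(\sigma)\Big).$$

*Proof.* For $c=(x,y)$, let $a_x(c)\le4$ be the number of pieces of $x$ that carry a descendant of $c$. Say that $x$ *splits* $c$ if $a_x(c)\ge2$. In that case $x$ is light and cut, or $x$ is heavy and $c$ encloses its cut. So the error term allows a cost of $O(A+\omega_y\pi_y)$ for each split.

In $\Phi_1$, a contact without descendants releases at least $A$, a split costs $O(A)$, and dividing a light string $g$ into pieces costs $O(Ad_g)$.

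For light $y$, let $\Delta_y\le d_y$ be the number of its contacts that are split by the other string. A piece of $y$ has at most $d_y+3\Delta_y<4D$ contacts, and weight at most $\omega_y(1+3\Delta_y/d_y)$. Hence a piece $f'$ has size at most $s^\circ(f')+e_f$, where
$$e_f\lesssim\sum_{c=(f,y)\text{ split by }y}\omega_y+\sum_{c=(f,y),\ y\text{ light}}\omega_y\frac{\Delta_y}{d_y}\lesssim s_f.$$
The resulting error is $O(\sum_fs_fe_f/S)$. The first sum contributes $O(\pi_f)$ for each split, and the second contributes $O(\sum_y\Delta_y\omega_y\pi_y)$ in total. Both are allowed.

Overlapping descendants come from equal or overlapping contacts. An overlapping pair of light contacts on $f$ yields $O(1)$ overlapping pairs. It yields more than one only if one of the light strings is cut, or if both contacts enclose the cut of $f$. These cases are covered by $o(c)/S$ and $\delta_f^2/S$. Descendants of a single light contact cost $O(1/S)=O(A)$, since $S>1$ whenever light contacts exist. Finally, an additional heavy piece costs $S$. ∎

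We also need one variant. Suppose that a heavy string $f$ is cut at $\sigma_f(g)$, where $g$ is light, and that the new curve is a *light* string running alongside $g$. Then Lemma 10 holds with $g$ counted as cut. Indeed, regard the new string as a second piece of $g$. Its possible single crossing with $g$ replaces a lost contact with $f$, so both pieces have at most $d_g$ contacts.

## 5 Proof of Lemma 6

Fix an optimal configuration, so that no modification decreases $\Phi$. Put $P=\sum_fP_f$ and
$$M_j=\sum_{f\text{ heavy}}s_f\pi_f^{\,j}+\sum_{g\text{ light}}d_g\omega_g\pi_g^{\,j}\qquad(j=0,1,2).$$
Thus $M_0=M$ and $\sum_fs_f^2\le SM_1$. For light $g$ we have $d_g\le d_g/\omega_g=D\omega_g$. Summing the three terms of $\chi(g)$ separately gives
$$\sum_gD\omega_g\chi(g)\le SR+DM_1+2P/A.\tag{1}$$

For a subarc $\sigma$ of a heavy string $f$, let $q_f(\sigma)$ and $\nu_f(\sigma)$ be the number and the total weight of the contacts contained in $\sigma$. Let $\ell_f(\sigma)$ be the sum of $w_y$ over the crossings on $\sigma$ of passive pairs $f,y$.

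Below, $\sum_c$ ranges over all heavy $f$ and all contacts $c=(f,y)$ on $f$. A contact of two heavy strings thus occurs once on each. We write $q(c),\nu(c),\ell(c)$ for the values at the hull $\sigma_f(y)$, and set
$$V(c)=Aq(c)+\nu(c)s_f/S.$$
Note that $q(c)\ge1$.

We first bound the contribution of light contacts.

**Lemma 11.** $\displaystyle\sum_{c\text{ light}}\big(V(c)+\ell(c)\big)+P+\frac1S\sum_f\delta_f^3\lesssim SM_1$.

*Proof.* Let $c=(f,g)$ be light. Replace $\sigma_f(g)$ by a curve alongside $g$, which remains part of $f$. Its crossings with each light string form one new contact. Every heavy string that it crosses becomes or remains a partner of $f$. This creates at most $d_g$ contacts.

Erasing $\sigma_f(g)$ releases at least $V(c)+\ell(c)+r(c)/S$, where $r(c)$ is the number of overlapping pairs of light contacts on $f$ that it destroys.

The new contacts cost $O(Ad_g)$ in $\Phi_1$. They overlap only each other and contacts enclosing $\sigma_f(g)$, so they add at most $d_g(d_g+o(c))$ to $P_f$. They add at most $d_g$ to $s_f$, at most $1$ to the size of each other heavy partner of $g$, and at most $\omega_y/d_y$ to the weight of each light partner $y$ of $g$. Altogether no size grows by more than $O(d_g)=O(S)$, so the squared sizes cost $O(d_g\pi_f+\chi(g))$. By optimality,
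$$V(c)+\ell(c)+r(c)/S\lesssim\chi(g)+d_g\pi_f+d_g\,o(c)/S.$$
Divide by $\omega_c$ and sum over all light $c$. By (1),
$$\sum_{c\text{ light}}\frac{V(c)+\ell(c)+r(c)/S}{\omega_c}\lesssim SM_1+\frac PA.\tag{2}$$

Order the light contacts on each $f$ by nondecreasing weight. Let $k(c)$ be the maximum, over the two ends of the interval of $c$, of the number of earlier intervals containing that end. An earlier interval that meets the interval of $c$ lies inside it or contains one of its ends. Hence $P\le\sum_{c\text{ light}}(q(c)+2k(c))$.

Among three intervals with a common point, there is one whose erasure destroys the overlap of the other two. If one interval contains another, take the outer one; otherwise take the middle one. Erasing a larger subarc has the same effect. Consequently,
$$\sum_{c\text{ light}}\frac1{\omega_c}\binom{k(c)}2\le\sum_{c\text{ light}}\frac{r(c)}{\omega_c},\qquad \sum_f\binom{\delta_f}3\le\sum_{c\text{ light}}r(c).$$
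Since $S\omega_c\ge1$, we have $k(c)\le3S\omega_c+\binom{k(c)}2/(S\omega_c)$. Also $\sum_{c\text{ light}}\omega_c\le R$. So (2) gives $P\lesssim SM_1+P/A$, and hence $P\lesssim SM_1$ for large $A$.

The remaining bounds now follow from (2), because at most $SR$ heavy strings have $\delta_f\ge1$. ∎

Let $Q_f$ be the number of pairs of partners of $f$ whose hulls on $f$ intersect. For such a pair, one hull contains an end of the other. The contact at that end either lies inside the first hull or overlaps a contact of the first partner. A light contact that overlaps a heavy one lies inside its interval or covers one of its ends. Thus $Q_f\lesssim s_f^2+\delta_f^2+P_f+\sum_{c\text{ on }f}q(c)$. From (1) and Lemma 11 we obtain
$$\sum_gd_g\chi(g)\lesssim SM_1,\qquad\sum_f\delta_f^2\lesssim SM_1,\qquad \sum_f(Q_f+d_f)\lesssim SM_1+\sum_{c\text{ heavy}}q(c).\tag{3}$$

The next lemma says that contacts are rarely nested: it gains a factor of $A$ over the trivial count. This is what will make cuts cheap.

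**Lemma 12.** $\displaystyle\sum_{c\text{ heavy}}V(c)\lesssim SM_1$.

*Proof.* For each heavy $u$, consider the following *surgery at $u$*. The only road is $u$, and $Z=\emptyset$. For every partner $x$, replace $\sigma_x(u)$ by a leg inside $\sigma_u(x)$. This is a cut if $x$ is light and a bypass if $x$ is heavy. Each surgery is applied separately to the optimal configuration, and we sum the changes of $\Phi$ over all $u$.

Crossings among new curves cost at most $s_u^2+\varepsilon(Q_u+d_u)$. The fixed crossings of $u$ itself become cheaper. The dead curve replacing a light partner $g$ costs at most $\varepsilon\ell_u(\sigma_u(g))$ at fixed crossings, and the cut of $g$ costs $O(\chi(g))$. By (3) and Lemma 11, these costs total
$$O\Big(SM_1+\varepsilon\sum_{c\text{ heavy}}q(c)\Big).\tag{4}$$

It remains to treat bypasses at fixed crossings. Let $u,f$ be heavy partners, and let $b$ form a passive pair with $u$. Let $t=t(u,f,b)$ be the number of crossings of $u$ and $b$ on $\sigma_u(f)$. In the surgery at $u$, the bypass of $f$ crosses $b$ at most $t$ times. In the surgery at $f$, the $t$ old crossings are erased.

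*Case 1: $b$ is not a partner of $f$.* The surgery at $f$ leaves $b$ unchanged, so no other triple claims these erased crossings. The gain $tw_b$ cancels the cost, which is at most $tw_b$.

*Case 2: $b$ is a partner of $f$.* Then $b$ is heavy. In the surgery at $f$, the erased crossings may also be claimed by the triple $(b,f,u)$, but by no other. We therefore credit $t/2$ to $(u,f,b)$.

Let $W=A+s_f/S$. In the surgery at $u$, we make the pair $f,b$ passive if its contact lies in $\sigma_f(u)$ and $t\le W$. Otherwise we keep it active, and its new crossings cost nothing. Suppose that the contact lies in $\sigma_f(u)$. If $t\le W$, then by Lemma 10 the net gain is at least $W-t+t/2\ge W/2$. If $t>W$, the credit alone exceeds $W/2$.

Every other contact $(f,y)$ contained in $\sigma_f(u)$ is left without descendants in the surgery at $u$. Any new crossing of $f$ and $y$ is already counted in (4). Since $s_f^2-s^\circ(f)^2\ge s_f(s_f-s^\circ(f))$, Lemma 10 gives this contact a gain of $\omega_ys_f/S$ on $f$. It also gives a gain of $A$, shared between at most two strings.

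The total gain is thus at least $\frac12\sum_{c\text{ heavy}}V(c)$. By optimality it is at most (4). As $V(c)\ge Aq(c)$, the lemma follows. ∎

**Lemma 13.** *We have $M_1,M_2\lesssim M$ and $\sum_c\ell(c)\lesssim SM$.*

*Proof.* We take a weighted sum of two kinds of modifications.

- For each heavy $u$, with coefficient $1$, perform the surgery at $u$, but cut all partners.
- For each light contact $c=(f,g)$, with coefficient $\omega_c$, cut $f$ at $\sigma_f(g)$ as in the variant of Lemma 10.

Thus, for every contact $c=(f,y)$ on a heavy string $f$, we cut $f$ at $\sigma_f(y)$ with coefficient $\omega_c$.

Let $L=\sum_{c\text{ heavy}}\ell(c)$. By (3) and Lemmas 11 and 12, the new passive crossings and the terms $\chi(g)$ cost at most $\varepsilon L+O(SM_1)$. The erased passive crossings release at least $L/2$.

Orient $f$, and let $s^-(c)$ be the total weight of the contacts whose intervals begin before that of $c$. The first piece of $f$ has $s^\circ\le s^-(c)$, and
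$$\sum_{c\text{ on }f}\omega_cs^-(c)^2\le\int_0^{s_f}x^2\,dx=s_f^3/3.$$
The last piece is symmetric. Lemma 10 and optimality therefore give
$$\frac1S\sum_fs_f^3+L\lesssim SM_1+\sum_{c=(f,y)}\omega_c\chi_f(\sigma_f(y))\lesssim SM_1+\sum_f\frac{s_f\delta_f^2}S+\sum_{c=(f,y)}\nu(c)(A+\omega_y\pi_y).\tag{5}$$
In the last step we grouped the terms by the enclosing contact.

For every $\lambda\ge1$,
$$s_f\delta_f^2\le s_f^3/\lambda+\lambda\delta_f^3,\qquad \nu(c)\omega_y\pi_y\le\lambda\nu(c)\pi_f+S\omega_y\pi_y^2/\lambda.$$
For the second inequality, note that $\pi_y>\lambda\pi_f$ implies $\nu(c)\le S\pi_f<S\pi_y/\lambda$.

Now $\nu(c)(A+\pi_f)\lesssim V(c)$ and $\sum_c\omega_y\pi_y^2\le M_2$. So Lemmas 11 and 12 bound the right side of (5) by $O(\lambda SM_1+SM_2/\lambda)$. Applying Jensen's inequality to the definition of $\pi_g$ shows that $M_2\lesssim M+\sum_fs_f^3/S^2$. Hence
$$SM_2+L\lesssim\lambda SM_1+SM_2/\lambda.$$
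Taking $\lambda$ to be a large absolute constant, we get $SM_2+L\lesssim SM_1$. Finally, $M_1^2\le MM_2$ by the Cauchy–Schwarz inequality, so $M_1\lesssim M$. ∎

Since $\sum_fs_f^2\le SM_1$ and $\sum_fs_f^3\le S^2M_2$, Lemma 6 follows from Lemmas 11 and 13.

## 6 Proof of Lemma 7

Suppose, to the contrary, that an optimal configuration at a scale $D\ge1$ has $H>R$ and $H>\eta SN$. Then $M\le4H$ and $S\ge A$. We find many 4-cycles in the crossing graph, and decrease $\Phi$ by routing one string of a cycle along the other three.

### 6.1 Finding 4-cycles

Put $\mu_f(\sigma)=Aq_f(\sigma)+\ell_f(\sigma)$, and for heavy $f$ define
$$\kappa(f)=s_f^2+\delta_f^2+Q_f+\sum_{c=(f,y)}\big(\mu_f(\sigma_f(y))+S\omega_y\pi_y\big)+\sum_{g\text{ light partner of }f}\chi(g).$$
By (3) and Lemmas 11–13, $\sum_f\kappa(f)\lesssim SH$.

Call $f$ *regular* if $\kappa(f)\le KS^2$. There are $O(H/(KS))$ other heavy strings. By Cauchy–Schwarz, their sizes sum to $O(H/\sqrt K)$. Fix an absolute constant $K$ such that at least $H/2$ active pairs consist of regular strings. From now on, implied constants may depend on $\eta$.

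Regular strings have the following properties.

**(P1)** There is a threshold $T=\Theta(\sqrt A\,S)$ such that, whenever $\mu_f(\sigma)\ge T$, the term $O(\chi_f(\sigma))$ in Lemma 10 is at most $\mu_f(\sigma)/4$. Indeed, the hull of every contact enclosing $\sigma$ contains $\sigma$. So there are $O(S^2/\mu_f(\sigma))$ such contacts, and $\chi_f(\sigma)\lesssim S+AS^2/\mu_f(\sigma)$.

**(P2)** A subarc $\sigma$ of $f$ meets $O(q_f(\sigma)+S)$ hulls. Indeed, $Q_f\lesssim S^2$ implies that each end of $\sigma$ lies in $O(S)$ hulls.

**(P3)** A passive pair of regular strings has $O(A)$ crossings, since making it active would cost $O(A)$.

Let $z$ be the maximum average degree of a subgraph of the crossing graph of the regular strings. (Up to a constant factor, this is the pseudoarboricity that governs gap-planarity in [1].) We choose a subgraph $\Gamma$ with $n$ vertices and average degree $m$, and a *mark* for each of its edges.

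*Case 1: $z\ge400T$.* Apply Lemma 2 to all edges of a subgraph of average degree $z$. We get $n\lesssim z$ strings with at least $nz/4$ crossing pairs. Only $O(nS)$ of these pairs are active. Let $\Gamma$ consist of the passive ones, so that $m\ge z/4$. The mark of an edge is one of its crossings. Set $a=1$.

*Case 2: $z<400T$.* Apply Lemma 2 with $F$ the set of active pairs. We get a graph $\Gamma$ of active pairs with $n\lesssim\sqrt A\,S$ and $m\ge\eta S/2$. Its degrees are $O(S)$. The mark of an edge is its contact. Set $a=A$.

In both cases a mark contained in $\sigma$ contributes $a$ to $\mu_f(\sigma)$. Moreover, $\Gamma$ has maximum degree $O(m)$, and
$$m\gtrsim S,\qquad n\lesssim\sqrt A\,m,\qquad am\ge100T,\qquad am^3\gtrsim\sqrt A\,nS^2.\tag{6}$$

An active pair $x,y$ of vertices of $\Gamma$ is *long* if $\mu_x(\sigma_x(y))>AS$ or $\mu_y(\sigma_y(x))>AS$. There are $O(nS/A)$ long pairs. A path or cycle of $\Gamma$ is *clean* if no two of its vertices form a long pair.

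Suppose that a vertex $f$ has two neighbors on a given path or cycle. Its *span* $\tau_f$ is the smallest subarc of $f$ containing the two corresponding marks. Let $B$ be the sum of $\mu_f(\tau_f)$ over all clean ordered 4-cycles $(f,u,g,v)$ with $\mu_f(\tau_f)\ge T$. We claim that
$$B\gtrsim am^5.\tag{7}$$

Of any three marks on $f$, one lies in the span of the other two. So if $f$ has degree $j\ge m/2$, then the span of two of its marks contains at least $j/3$ marks on average. At least a sixth of these spans contain at least $j/6$ marks. This gives $\Omega(nm^2)$ paths $(u,f,v)$ with $\mu_f(\tau_f)\ge am/12\ge T$.

By Cauchy–Schwarz, there are $\Omega(m^4)$ ordered pairs of such paths with the same ends. Of these pairs, $O(nm^2)$ repeat a path, and the others form 4-cycles. Any two vertices lie on $O(m^2)$ common 4-cycles, so $O(nSm^2/A)$ cycles are not clean. By (6) and $S\ge A$, both exceptional counts are $O(m^4/\sqrt A)$. This proves (7).

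### 6.2 Routing along a path

For each clean path $(u,g,v)$ of $\Gamma$, we define a surgery with roads $u,g,v$. Let $Z$ consist of the hulls of the active pairs among the roads, together with the marks of $ug$ and $gv$ on both of their roads. The crossings in these two marks are junctions. Write $q(Z)$ and $\ell(Z)$ for the sums over the arcs of $Z$. Cleanness gives $q(Z)\lesssim S$ and $\ell(Z)\lesssim AS$.

A string $f$ is *served* if $(f,u,g,v)$ is a clean 4-cycle and $\mu_f(\tau_f)\ge T$. We cut each served $f$ at $\tau_f$. Both ends of $\tau_f$ lie on $\tau_u\cup\tau_v$, so we can route the new curve within $\tau_u\cup\tau_g\cup\tau_v$.

Next, traverse each non-road partner $x$ of a road, or each piece of $x$ if it was served. On reaching a crossing with a road $r$ that is a partner of $x$, erase everything up to the last crossing of this piece with $r$, and continue from there. Replace the erased arc by a *side leg* inside $\sigma_r(x)$. This is a cut if $x$ is light and a bypass if $x$ is heavy.

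Each piece gets at most one side leg per road. All fixed crossings belong to passive pairs, so no new curve crosses a light string. We draw the routes by Lemma 9.

Each contact or passive crossing in an erased span $\tau_f$ is counted by at most two served strings. By Lemma 10 and (P1), the cuts of the served strings give a net gain of at least $\frac14\sum_f\mu_f(\tau_f)$. The cuts of light strings cost $O(S^2)$, since the roads are regular.

We now bound the cost of the new crossings. There are $O(m)$ served strings and $O(S)$ heavy side legs. By (P2), $O(S)$ side legs meet $Z$. By (P2) and (P3), there are $O(A)$ overpasses, each passed by $O(m)$ legs.

- At each fixed crossing, the redrawn roads cost $O(\varepsilon)$ times what the old road did. This is no increase.
- Away from overpasses, side legs cross one another and the redrawn roads $O(S^2+\sum_r(Q_r+d_r))=O(S^2)$ times.
- At fixed crossings, side legs cost $O(S^2+S\ell(Z))$.
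- At overpasses, pairs of heavy side legs cost $O(S\beta)$, where $\beta$ counts the pairs of a heavy side leg and an overpass contained in it. Indeed, one branch of every overpass lies outside $Z$, and a leg drawn along that branch contains the overpass.
- All remaining crossings involve a dead curve, and either lie at an overpass or involve a served route or two roads. By (P2), they cost
$$O\Big(\varepsilon Am^2+\varepsilon\sum_{f\text{ served}}\big(\mu_u(\tau_u)+\mu_g(\tau_g)+\mu_v(\tau_v)\big)\Big).$$

Sum over all $O(nm^2)$ clean paths. Any two strings lie on $O(m)$ common paths, and every road $r$ satisfies $\sum_x\ell_r(\sigma_r(x))\lesssim S^2$. Hence $\ell(Z)+\beta$ sums to $O(nmS^2+nm^2)$, where the second term accounts for the marks. As $S\lesssim m$, the light cuts and the first four items cost $O(nm^2S^2)$ in total.

The set of clean ordered 4-cycles is invariant under rotation and has $O(nm^3)$ members. Thus each of $\mu_u(\tau_u)$, $\mu_g(\tau_g)$, and $\mu_v(\tau_v)$ sums to at most $B+O(Tnm^3)$. Also $Tnm^3\lesssim Anm^4$. None of the surgeries decreases $\Phi$, so by (6),
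$$B\lesssim\varepsilon B+nm^2S^2+\frac{nm^4}{A}\lesssim\varepsilon B+\frac{am^5}{\sqrt A}.$$
For large $A$ this contradicts (7), which completes the proof of Lemma 7. ∎

## 7 Conclusions and open problems

We have shown that the crossing number and the pair-crossing number agree up to an absolute constant factor. The proof leaves several questions unanswered.

(i) Our constant is very large. What is the smallest $C$ for which Theorem 5 holds?

(ii) Suppose that every edge of a drawing crosses at most $k$ other edges. Theorem 5 gives a drawing with $O(k)$ crossings per edge on average. Is there one with $O(k)$ crossings on every edge?

(iii) Let $G$ be a $k$-degenerate crossing graph in the sense of [4], with multiple crossings allowed. Theorem 5 gives $\mathrm{cr}(G')=O(k|E(G')|)$ for every subgraph $G'$ of $G$. Is $G$ also $O(k)$-gap-planar?

(iv) Can the constant in Corollary 8 be chosen independently of the surface?
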